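\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{case*}{Case}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\title{Tilings of the Disc by Finitely Many Disjoint Congruent Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove that the closed disc and the open disc can each be partitioned into finitely many, and more than one, pairwise congruent sets. This settles the planar case of the divisibility problem for balls, which goes back to van der Waerden and Wagon. The partitions are flip modifications of rotationally symmetric arrangements. The flips cover the centre, and the rest of the tile comes from a perfect matching in an infinite hypergraph.
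\end{abstract}

\tableofcontents

\section{Introduction}

A subset of Euclidean space is \textit{$n$-divisible} if it is the union of $n$ pairwise disjoint congruent sets. We call such a partition a \textit{tiling}. The tiles may be arbitrary sets, but every point must lie in exactly one of them. The question for balls began in 1949, when van der Waerden \cite{vdw} asked for a proof that the disc is not $2$-divisible. Gustin \cite{gu} showed that open and closed intervals are not $n$-divisible for any finite $n\ge2$. Wagon \cite{wa} showed that a ball in $\R^d$ is not $n$-divisible for $2\le n\le d$, and Richter \cite{ri} showed that a typical convex body is not divisible at all. In the other direction, Kiss and Laczkovich \cite{kl} divided the ball into finitely many congruent pieces when $3\mid d$, and Kiss and Somlai \cite{ks} did so for $d=4$ and all $d\ge6$. To our knowledge, the dimensions $2$ and $5$ have remained open. The known constructions use generic isometries with very few relations. These are not available in the plane, whose isometry group is solvable.

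This paper settles the case of the disc.

\begin{theorem*}
The closed disc is $n$-divisible for infinitely many positive integers $n$. The same is true of the open disc.
\end{theorem*}

The disc without its centre is tiled by half-open sectors. This is the planar analogue of an earth map tiling of the sphere, and the only obstacle is the pole. Cheung and Luk \cite{cl} derive new spherical tilings from earth map tilings by \textit{flip modifications}, a notion they attribute to Yan and collaborators. A block of time zones is replaced by its mirror image, which fills the same region but changes what meets at the poles. For tilings of the disc with shared boundaries, built from symmetric wedges, see Haddley and Worsley \cite{hw}. We flip blocks that are mirror symmetric \textit{except for a countable set}. Suitable flips then change the covered set by finitely many points, one of which is the pole.

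Section \ref{SecFlip} constructs the flips and reduces the theorem to an exact covering problem, which Sections \ref{SecAbs}--\ref{SecTil} solve. Several ingredients are borrowed. Gaining a point by an irrational rotation is classical \cite{tw}. We use R\"odl's nibble \cite{ro} and the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{rrs}. Keevash and Lim \cite{kli} recently combined a nibble with absorption for a different tiling problem. The passage from signed sums to disjoint sums is in the spirit of Keevash \cite{ke}, and handing leftovers from one absorber to the next resembles iterative absorption \cite{gklo}.

The proof uses reflections and the axiom of choice. We do not claim that the tiles are measurable, and we do not determine the least possible $n\ge2$.

\section{Basic Techniques}

\subsection{Notations and Conventions}

The plane is $\C$, and $B$ is the closed or the open unit disc. We write $C_n$ for the group of $n$-th roots of unity, $\omega=e^{2\pi i/3}$ and $\zeta=e^{2\pi i/8}$. The field generated by all roots of unity is $K$.

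Throughout, $m\equiv15 \pmod{720}$ is sufficiently large. Thus $m\equiv15\pmod{16}$, $15\mid m$ and $9\nmid m$. The symbols $O$ and $o$ refer to $m\to\infty$ and are uniform in all points, lines and vertices.

\subsubsection*{Vertices}

Let $G$ be the dihedral group generated by $C_m$ and complex conjugation, and $H$ the one generated by $C_4$ and complex conjugation. The \textit{mirrors} are the lines $\rho\R$ with $\rho\in C_m$. As $m$ is odd, $z\ne0$ is on a mirror if and only if $z/\bar z\in C_m$.

A \textit{vertex} is the $G$-orbit $v=[z]$ of a point $z\ne0$, and its \textit{radius} is $|v|=|z|$. A \textit{mirror vertex} lies on the mirrors. It is a single $C_m$-orbit and contains exactly one real number. Every other vertex is \textit{free} and consists of two conjugate $C_m$-orbits, its \textit{halves}.

\subsubsection*{Frames}

A \textit{frame} is an isometry $f$ of $\C$, where $f$ and $\gamma f$ are identified for $\gamma\in G$. It can be written as $f(y)=\lambda(y-p_f)$ with $|\lambda|=1$, and $p_f$ is its \textit{centre}. For a vertex $v$, the set $f^{-1}(v)$ consists of the corners of one or two regular $m$-gons with centre $p_f$ and radius $|v|$.

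A \textit{configuration} is a finite set of frames. It is \textit{simple} if the centres are distinct. Its \textit{realisation at $y$} is the family of the $[f(y)]$. The following fact will be used often: if $p_f\ne p_{f'}$, then $[f(y)]$ and $[f'(y)]$ determine $y$ up to two choices, since $y$ lies on two circles with different centres.

\subsection{Combinatorics}

We use three standard tools, all of which can be found in \cite{as}.
\begin{itemize}
\item \textit{Local lemma.} Suppose that each event in a family depends on finitely many independent finite-valued variables, has probability at most $p$, and shares variables with fewer than $D$ others. If $epD\le1$, then some outcome avoids all the events. For infinite families this follows from the finite case by Tychonoff's theorem.
\item \textit{Bounded differences.} If $Y$ depends on $n$ independent variables, each of which affects it by at most $a$, then $\Pr(|Y-\mathbb EY|>s)\le2e^{-s^2/(2na^2)}$.
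\item \textit{Kim--Vu inequality} \cite{kv}. Let $Y$ be a multilinear polynomial of degree $d$ with non-negative coefficients in $n$ independent $0/1$ variables. Let $M'$ be the largest expectation of a partial derivative of positive order, and $M=\max(M',\mathbb EY)$. There are constants $a_d,b_d$ such that $\Pr(|Y-\mathbb EY|>a_d\sqrt{MM'}s^d)\le b_dn^{d-1}e^{-s}$ for $s>1$.
\end{itemize}

\begin{lem}\label{TransLem}
In a graph with degrees at most $D$, where $D$ is a positive integer, consider disjoint sets of at least $6D$ vertices each. Then we can choose one vertex from each set so that no two chosen vertices are adjacent.
\end{lem}

\begin{proof}
Cut each set down to size $6D$ and choose at random. Both ends of a given edge are chosen with probability at most $1/(36D^2)$, and this event shares variables with fewer than $12D^2$ others. The local lemma applies.
\end{proof}

Next is a local form of the nibble. In a hypergraph with non-negative edge weights, the \textit{load} of a vertex is the total weight of the edges containing it. Parallel edges are allowed.

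\begin{lem}\label{NibLem} (Nibble Lemma)
For each $m$, consider a possibly infinite hypergraph whose edges have size at most a constant $r$ and weights $w(e)=O(1/m)$. Suppose each vertex is in $O(m)$ edges, any two vertices are together in $O(1)$ edges, and all loads are at most $1+o(1)$. Suppose we are given test sets of size $O(m)$, consisting of vertices of load at least $1-o(1)$, and each vertex is in $O(m)$ test sets. Then for fixed $\kappa>0$ and large $m$, some matching leaves at most $\kappa m$ vertices of each test set uncovered.
\end{lem}

\begin{proof}
Rescale so that the loads are at most $1$. Fix a large constant $L$ and then a small constant $\tau$. We carry out $\lceil L/\tau\rceil$ rounds, each on the hypergraph induced by the surviving vertices.

In a round, first bring each load up to $1$ by a temporary dummy edge of size one. Activate each edge $e$ independently with probability $\tau w(e)$, and let $\xi_e$ be the indicator. Add to the matching the active genuine edges that meet no other active edge. Then delete all vertices of all active edges.

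Let $n_v$ be the number of active edges containing $v$. For the surviving part $Q$ of a test set, consider the number of active dummy edges in $Q$ and the sums
\[
\sum_{v\in Q}n_v,\qquad \sum_{v\in Q}\binom{n_v}2,\qquad \sum_{e\ne e',\ e\cap e'\ne\emptyset}|e\cap Q|\,\xi_e\xi_{e'},
\]
all divided by $m$. Before division, the three sums have means $\tau|Q|$, at most $\tau^2|Q|/2$, and at most $r\tau^2|Q|$.

For a genuine edge $e\ni v$, let $n_{v,e}$ count the active edges that meet $e$ and miss $v$. Its mean is $\tau(|e|-1)+O(1/m)$. Put $w'(e)=(1+\tau(|e|-1))w(e)$, and for each $v$ consider also
\[
\sum_{e\ni v}w'(e)n_{v,e},\qquad \sum_{e\ni v}w'(e)\binom{n_{v,e}}2 .
\]
All these polynomials have $M=O(1)$ and $M'=O(1/m)$. For the last two, this is because an edge missing $v$ meets only $O(1)$ edges through $v$. Each polynomial involves $m^{O(1)}$ variables and each variable occurs in $m^{O(1)}$ polynomials. By the Kim--Vu inequality with $s=\log^2m$ and the local lemma, there is an outcome in which all of them are within $o(1)$ of their means. We take this outcome.

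The indicator of $n=0$ lies between $1-n$ and $1-n+\binom n2$. Hence the $w'$-load of a surviving vertex, taken over surviving edges, is within $2r^2\tau^2$ of its previous load. Use $w'/(1+2r^2\tau^2)$ as the new weights. They are still $O(1/m)$, the loads are at most $1$, and each load has dropped by at most $4r^2\tau^2$. So in all rounds the dummy edges in test sets have weight at most $5r^2L\tau$.

In each round, at least $\tau|Q|/2-o(m)$ vertices of $Q$ are deleted. At most $(5r^2L+r)\tau^2|Q|+o(m)$ are deleted without being covered. In the end a test set $Q$ has at most $(e^{-L/2}+12r^2L^2\tau)|Q|+o(m)$ uncovered vertices. This is at most $\kappa m$ for suitable $L$ and $\tau$.
\end{proof}

\subsection{Signed Sums}

Consider the set of $16$ points
\[
T=\{\pm1\pm\zeta\pm\zeta^2\pm\zeta^3\}.
\]
It is invariant under $H$ and under multiplication by $\zeta$. Conjugation changes the sign of the coefficient of $\zeta^2$, so no point of $T$ is real. Hence none is on a line $\zeta^j\R$, and $H$ acts freely on $T$. A \textit{copy} of $T$ is a set $p+\lambda T$ with $|\lambda|=1$. In sums of sets, a set stands for its indicator function. The next lemma is an integral statement of the kind studied in the discrete Pompeiu problem \cite{kl2}.

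\begin{lem}\label{SignLem}
Let $\Delta$ consist of $16$ points, each of which is $0$ or a root of unity. Then $\Delta$ is a signed sum of copies $p+\lambda T$ with $p,\lambda\in K$, and the number of copies is bounded by an absolute constant.
\end{lem}

\begin{proof}
We work in the integral group ring of $(K,+)$, with basis $X^u$. The signed sums of copies form the ideal $I$ generated by
\[
\prod_{j=0}^3\bigl(X^{\lambda\zeta^j}+X^{-\lambda\zeta^j}\bigr),\qquad\lambda\in K,\ |\lambda|=1.
\]

We claim that every prime ideal $\mathfrak p\supset I$ contains $X^n-1$ for some positive integer $n$. Otherwise there is a $\Q$-linear functional $\ell\ne0$ on $\Q(\zeta)$ that vanishes at every $u$ with $X^u-1\in\mathfrak p$. For each $\lambda$, one of the four factors is in $\mathfrak p$, and so is the corresponding $X^{4\lambda\zeta^j}-1$. Therefore $\prod_j\ell(\zeta^jx/\bar x)=0$ for all non-zero $x\in\Q(\zeta)$. Each factor is a rational function of the four rational coordinates of $x$, so one factor vanishes identically. Since $x=1+\zeta^l$ gives $x/\bar x=\zeta^l$ for $l=0,1,2,3$, we get $\ell=0$, a contradiction.

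A multiplicative set disjoint from $I$ is disjoint from some prime ideal containing $I$. So some product of elements $X^n-1$ lies in $I$, and some $X^n-1$ is nilpotent modulo $I$.

Let $U$ be the set of $u\in K$ with $X^u-1$ nilpotent modulo $I$, and $U'$ the set of $u$ with $X^u-1\in I$. Both are additive groups, stable under multiplication by elements of $K$ of modulus $1$. If such a group contains a positive integer $n$, then it contains $1=n\lambda+n\bar\lambda$, where $\lambda=(1+\sqrt{1-4n^2})/(2n)\in K$. It then also contains $T$.

Thus $T\subset U$, and $16$ is nilpotent modulo $I$. Expanding $(1+(X^1-1))^{2^l}$ gives $2^l\in U'$ for large $l$. Hence $X^1-1\in I$ and $16\in I$. Fix expressions for these two elements as signed sums of copies. Rotating the first gives an expression for $X^x-1$, for any root of unity $x$. Finally $\Delta=16+\sum_{x\in\Delta}(X^x-1)$.
\end{proof}

\subsection{Geometry}

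Beukers and Smyth \cite{bs} proved the following. Let a Laurent polynomial in $X,Y$ with complex coefficients have a Newton polygon of area $a>0$, and no factor $X^jY^l-\rho$ with $(j,l)\ne(0,0)$ and $\rho$ a root of unity. Then it vanishes at no more than $22a$ pairs of roots of unity.

\begin{lem}\label{LineLem}
\begin{enumerate}
\item Let $\ell$ be a line. A regular $m$-gon whose centre is not $0$ has $O(1)$ corners in $G\ell$, unless both $\ell$ and the circumcircle pass through $0$.
\item Let $f,f'$ be frames with $f'f^{-1}(z)=\lambda(z-p)$ and $p\ne0$. If $v\ne[-\lambda^2p]$, then $f'(y)$ is on a mirror for only $O(1)$ points $y\in f^{-1}(v)$.
\end{enumerate}
\end{lem}

We call $[-\lambda^2p]$ the \textit{exceptional vertex} of $(f,f')$. Its radius is $|p_f-p_{f'}|$.

\begin{proof}
Let the corners be $b+\rho a$ with $\rho\in C_m$. Write $\ell$ or $\bar\ell$ as $\operatorname{Re}(uz)=s$ with $|u|=1$. If $\rho'(b+\rho a)$ is on this line, then $(X,Y)=(\rho\rho',\rho')$ is a zero of
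\[
uaX+\overline{ua}X^{-1}+ubY+\overline{ub}Y^{-1}-2s .
\]
The Newton polygon has area $2$. A binomial factor would make the polynomial vanish along a curve $(X_0t^j,Y_0t^l)$ with $|X_0|=|Y_0|=1$ and $(j,l)\ne(0,0)$. Comparing powers of $t$ forces $|j|=|l|$, $|a|=|b|$ and $s=0$. This proves the first statement.

If the bound in the second statement fails, then $|v|=|p|$ by the first, and $x=\lambda(z-p)$ is on a mirror for some $z\in v$ with $z\ne p$. From $|z|=|p|$ we get $x/\bar x=-\lambda^2z/\bar p$. This lies in $C_m$, so $v=[-\lambda^2p]$.
\end{proof}

Let $\Omega$ be the cone of all $p\ne0$ with $|\arg p|\le\pi/4$.

\begin{lem}\label{ConeLem}
If $0<|y|\le1$, $|\arg y|\le\pi/12$, $p\in\Omega$ and $|p|<1$, then $|y-p|\le\max(|y|,|p|)$ and $|y-p|<1$.
\end{lem}

\begin{proof}
The angle between $y$ and $p$ is at most $\pi/3$, so $|y-p|^2\le|y|^2+|p|^2-|y||p|$.
\end{proof}

\section{Flip Modifications}\label{SecFlip}

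\subsection{Covering the Centre}

Write $T=T_1\sqcup\overline{T_1}$ with $iT_1=T_1$. For a transcendental $\theta$ of modulus $1$, put
\[
E=\bigcup_{j\ge0}\theta^{2j+1}T_1,\qquad \hat T=\bigcup_{j\ge0}\bigl(\theta^{2j}T_1\cup\theta^{-2j}\overline{T_1}\bigr).
\]
Then
\begin{equation}\label{FlipEq}
\theta^{-1}\bar E\sqcup\theta E=\hat T\setminus T,\qquad \theta^{-1}E\sqcup\theta\bar E=\hat T.
\end{equation}
So flipping two copies of $E$ gains exactly the set $T$. We combine such flips to gain the origin. The \textit{degree} of a Laurent polynomial in $\theta$ is the largest absolute value of an exponent in it.

\begin{proposition}\label{FlipProp}
There are finitely many numbers $\mu_s$ of modulus $1$, algebraically independent over $K(\theta)$ and generating a field $F$ over $K$, a set $W_1$ of $O(1)$ isometries $y\mapsto\lambda\theta^{\pm1}y+p$ with $\lambda,p\in F\setminus\{0\}$, and sets $E_{\gamma,w}\in\{E,\bar E\}$ for $\gamma\in G$ and $w\in W_1$, with the following properties.
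\begin{enumerate}
\item The frames $wh$, for $w\in W_1$ and $h\in H$, have distinct centres.
\item The sets $\gamma w(E_{\gamma,w})$ are pairwise disjoint, with union $\{0\}\cup C_m\cup Y$. Here $Y\subset F[\theta,\theta^{-1}]\setminus K(\theta)$ is a bounded union of free vertices, with $O(1)$ vertices of each degree.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho_1=e^{2\pi i/m}$, $\Delta_0=\{0,1,\rho_1,\dots,\rho_1^{14}\}$ and $\Delta_1=\{1,\rho_1,\dots,\rho_1^{15}\}$. Then
\begin{equation}\label{PoleEq}
\{0\}\cup C_m=\Delta_0\sqcup\bigsqcup_{0\le j<(m-15)/16}\rho_1^{15+16j}\Delta_1.
\end{equation}
Let $\Delta$ be $\Delta_0$ or $\Delta_1$, and start from the signed sum in Lemma \ref{SignLem}. We will make its overlaps as simple as possible. Fix $a\in T$ and put $T'=T-a$. With $u$ running over $T'\setminus\{0\}$, any copy $S$, any point $x$ and any $\mu,\mu'$ of modulus $1$ satisfy
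\begin{align}
S&=\sum_{x\in S}(x+\mu T')-\sum_u(\mu u+S),\label{Grid1}\\
(x+\mu T')-(x+\mu'T')&=\sum_u(x+\mu u+\mu'T')-\sum_u(x+\mu'u+\mu T').\label{Grid2}
\end{align}
Both identities count a sumset by rows and by columns. Every use of \eqref{Grid1} below is with a new transcendental $\mu$.

First apply \eqref{Grid1} to every copy. Denote the resulting copies by $S_s=p_s+\lambda_sT$. Then $p_s\ne0$, and no $S_s$ contains two points of $K$.

Apply \eqref{Grid1} again, to each $S_s$ with a new $\mu_s$. For each point $x$, the signs of the copies $x+\mu_sT'$ with $x\in S_s$ add up to $1$ if $x\in\Delta$, and to $0$ otherwise. Pair off copies of opposite signs, leaving one positive copy when $x\in\Delta$, and apply \eqref{Grid2} to each pair. We obtain $\Delta=\sum\pm gT$, with $O(1)$ isometries $g$ of three types:
\[
\begin{array}{llll}
&g(z)&g^{-1}(0)&\\[2pt]
\text{I}&p_s+\lambda_sz+\mu_su&-(p_s+\mu_su)/\lambda_s&\\
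\text{II}&x+\mu_su+\mu_{s'}(z-a)&a-(x+\mu_su)/\mu_{s'}&s,s'\text{ paired at }x\\
\text{III}&x+\mu_s(z-a)&a-x/\mu_s&s\text{ unpaired at }x\in\Delta.
\end{array}
\]
In the rest of the proof, terms and coefficients refer to the variables $\mu_s$ of this second application.

Consider a point of some $g\hat T$. If it involves no variable, then it is a point of $\Delta$ and lies in just one set $g\hat T$, of type III. Suppose it is $x+\mu_sb$ with $b\ne0$. It lies in at most one set of type I, and only if $b\in T'$. It lies in at most one set of type II or III, and only if $x\in S_s$. If it is $x+\mu_sb+\mu_{s'}b'$ with $b,b'\ne0$, then it lies in at most two sets, both of type II, and in two only if $b,b'\in T'$.

Thus each point is in at most two sets $g\hat T$, and a point in two of them is in both sets $gT$. Since $\Delta=\sum\pm gT$, every point of $\bigcup gT$ outside $\Delta$ is in exactly one positive and one negative copy. Put $Y_\Delta=(\bigcup g\hat T)\setminus\Delta$. Then
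\begin{equation}\label{OnOff}
\bigsqcup_{g\text{ pos.}}g(\hat T\setminus T)\sqcup\bigsqcup_{g\text{ neg.}}g\hat T=Y_\Delta,\qquad
\bigsqcup_{g\text{ pos.}}g\hat T\sqcup\bigsqcup_{g\text{ neg.}}g(\hat T\setminus T)=Y_\Delta\sqcup\Delta .
\end{equation}

Let $W_1$ consist of the maps $y\mapsto g(\theta^{\pm1}y)$, for all $g$ arising from $\Delta_0$ and $\Delta_1$. By \eqref{FlipEq}, either union in \eqref{OnOff} is obtained by choosing $E$ or $\bar E$ for each of the relevant maps. We choose the second union for $\Delta_0$ when $\gamma=1$, and for $\Delta_1$ when $\gamma$ is one of the rotations $\rho_1^{15+16j}$ in \eqref{PoleEq}. In all other cases we choose the first.

Every point of $Y_{\Delta_0}\sqcup Y_{\Delta_1}$ is a non-constant affine function of the variables, and their coefficients are in $\Q(\zeta,\theta)$. This field meets $C_m$ only in $1$, and conjugation sends $\mu_s$ to $\mu_s^{-1}$. So these points lie in distinct free vertices. Let $Y$ be the union of these vertices. The second property now follows from \eqref{PoleEq}.

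The centres in the first property are the points $\theta^{\pm1}h(g^{-1}(0))$. As $\theta$ is transcendental over $F$, it suffices to show that $h(g^{-1}(0))=g'^{-1}(0)$ implies $h=1$ and $g=g'$.

\begin{case*}[Neither has type I]
Both constant terms are $a$, so $h=1$. The other terms determine the isometry, because type III with $x=0$ occurs only once.
\end{case*}

\begin{case*}[Both have type I]
The variable terms show that $s$ is the same and $h$ is a rotation. Then $p_s\ne0$ gives $h=1$, and $u$ is the same.
\end{case*}

\begin{case*}[Exactly one has type I]
Type II has a term $\mu_s/\mu_{s'}$, so the other has type III, with the same $s$ and $x\ne0$. The constant terms give $-p_s/\lambda_s\in Ha\subset T$. Then $S_s$ contains the two points $0$ and $x$ of $K$, a contradiction.
\end{case*}
This proves the first property.
\end{proof}

\subsection{Cells}

Let $\alpha$ be the automorphism of $F(\theta)$ that inverts the roots of unity of $3$-power order, and fixes those of order prime to $3$, all $\mu_s$, and $\theta$. It commutes with conjugation, and
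\begin{equation}\label{TwistEq}
\alpha(\rho)=\omega^j\rho\quad\text{for }\rho\in\omega^jC_{m/3}.
\end{equation}
A basis of $\R$ over $F(\theta)\cap\R$ containing $1$ is also a basis of $\C$ over $F(\theta)$. Extend $\alpha$ additively to $\C$ by applying it to the coordinates. The \textit{height} of $z$ is $\Phi(z)=|\alpha(z)|$. If $\lambda\in F(\theta)$ has modulus $1$, then so does $\alpha(\lambda)$, and
\[
\Phi(\lambda(y-p))=|\alpha(y)-\alpha(p)|.
\]
In particular, vertices have well defined heights.

Let $k_2=8|W_1|=O(1)$. Fix a constant $n$ such that $k_1=8n+1\ge288(k_2+1)$ for all $m$. Let $c>0$ be a small rational constant, to be fixed at the end of Section \ref{SecAbs}.

\begin{lem}\label{PrimLem}
There are $t_1,\dots,t_n=o(c)$, each of the form $c(2\rho+2\rho'-3)$ with $\rho,\rho'\in C_{m/3}$, such that the $8n$ points $ht_l$, $h\in H$, are distinct and no $c+ht_l$ is on a mirror.
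\end{lem}

\begin{proof}
Let $b=(3+\sqrt{-7})/4$, which has modulus $1$. Take $\rho'\in C_{m/3}$ nearest to $\bar b$, and let $\rho$ vary within $m^{-1/2}$ of $b$. This gives an unbounded number of values $t=o(c)$, all on one circle. For fixed $j$, the points $c+i^jt$ are corners of a regular $m$-gon of radius $2c$ and centre $c(1-2i^jb)+o(c)$. As $|1-2i^jb|^2\in\{2,8,5\pm\sqrt7\}$, Lemma \ref{LineLem} shows that only $O(1)$ of them are on mirrors. The points $c+i^j\bar t$ are their conjugates. Only $O(1)$ values $t$ lie on an axis of $H$ or in a given $H$-orbit. So the $t_l$ can be chosen one at a time.
\end{proof}

Shrink the whole picture of Proposition \ref{FlipProp} by a rational factor $\varepsilon>0$, keeping the names $E$, $Y$, $W_1$. We take $\varepsilon$ so small that $\varepsilon$, the points of $E\cup Y$, the centres of the $wh$, and the $\alpha$-images of these centres all have modulus less than $\min|t_l|$. Define
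\[
W=W_1\cup\{y\mapsto y+t_l\}_{l\le n},\qquad \cR=\{wh: w\in W,\ h\in H\},\qquad \sigma_j(y)=c+i^jy.
\]
The $k=8|W|$ frames of $\cR$ are called \textit{rigid}. The $k_2$ frames from $W_1$ are \textit{secondary}, and the other $8n$ are \textit{primary}. The frames $\sigma_0,\dots,\sigma_3$ are the \textit{options}. All these frames have distinct centres, and $p_f$ and $\alpha(p_f)$ are $o(c)$ for $f\in\cR$.

Let $A_0$ contain one point from each $C_4$-orbit in $E$. For a set $A$, consider the following $m(k+1)$ congruent copies:
\begin{equation}\label{TileEq}
\rho(c+A)\quad(\rho\in C_m),\qquad \gamma w\phi_{\gamma,w}(i^jA)\quad(\gamma\in G,\ w\in W,\ 0\le j\le3).
\end{equation}
Here the flip $\phi_{\gamma,w}$ is conjugation if $w\in W_1$ and $E_{\gamma,w}=\bar E$, and is the identity otherwise. We say that $A$ \textit{covers} the points of these copies, counted with multiplicity.

The set $A_0$ covers the origin, the mirror vertex $[\varepsilon]$, the set $Y$, the vertices $[y+t_l]$ for $y\in E$, and one half of $[c+y]$ for $y\in A_0$. The points $y+t_l$ and $c+y$ are distinct and have the form $a+b\theta^j$ with $a\in K$, $0\ne b\in\Q(\zeta)$ and $j>0$. So they lie in distinct free vertices outside $Y$. Hence $A_0$ covers no point twice.

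A \textit{cell} $(y;j,l)$ is the pair of points $i^jy$ and $\overline{i^ly}$, where all $[f(y)]$ with $f\in\cR$ are free vertices and $\sigma_j(y),\sigma_l(y)\ne0$. The $C_4$-images of the pair form the orbit $Hy$, which is unchanged by flips. So the cell covers
\[
[f(y)]\ \ (f\in\cR),\qquad C_m\,\sigma_j(y),\qquad C_m\,\overline{\sigma_l(y)}.
\]
We use cells in two ways.
\begin{itemize}
\item An \textit{edge} is a configuration $(\cR\cup\{\sigma_j\})g$, where $g$ is an isometry. If its realisation at $y$ consists of free vertices, then the cell $(g(y);j,j)$ covers exactly this realisation.
\item For $j\ne l$, the cells $(y;j,l)$ and $(y;l,j)$ each cover the rigid vertices, one $C_m$-orbit in $[\sigma_j(y)]$, and one in $[\sigma_l(y)]$. By choosing between the two cells, we can prescribe the orbit in $[\sigma_j(y)]$.
\end{itemize}

\begin{proposition}\label{RedProp}
If $A_0$ and a family of cells together cover every point of $B$ exactly once and cover nothing else, then $B$ is $m(k+1)$-divisible.
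\end{proposition}

\begin{proof}
No point can occur twice in $A_0$ and the cells, since its images would be covered twice. If $A$ is their union, then the indicator functions of the sets \eqref{TileEq} add up to that of $B$.
\end{proof}

\section{Absorbers}\label{SecAbs}

In this section we work with frames only. The implied constants do not depend on $c$.

\subsection{Wires}

For $u\in C_{4m}$, let $(p,u)$ denote the frame $y\mapsto(p-y)/u$. It depends only on $p$ and the \textit{direction} $uC_m$. For $g(y)=(q-y)/u$, the four options $\sigma_jg$ are the frames $(q+ci^ju,i^ju)$, and the rigid frames $\cR g$ have centres $q-up_f$. We call $q$ their \textit{hub}. The primary frames in $\cR g$ are $(q+ti^ju,i^ju)$, where $t$ is some $t_l$ or $\bar t_l$.

A \textit{step} passes from one of the four options to another, and uses the frames $\cR g$. Thus for any $\rho\in C_m$ and $j=1,2,3$ there is a step
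\[
(p,u)\longrightarrow(p+c(i^j-1)\rho u,\ i^ju),
\]
whose rigid frames have centres $p-\rho u(c+p_f)$. For $j=2$ we call it a \textit{half turn}. A half turn moves the centre by $-2c\rho u$ and reverses the direction.

A \textit{walk} is a sequence of consecutive steps, and its \textit{nodes} are the frames visited. Its \textit{inner frames} are the rigid frames of its steps and all nodes except the two ends. A \textit{wire} is a walk whose inner frames have distinct centres, different from those of the ends. The inner frames of a wire, together with either one of its ends, can be partitioned into edges.

\begin{lem}\label{WireLem} (Wire Lemma)
Given a walk of length $O(1)$ and $O(1)$ forbidden points, there is a wire of length $O(1)$ with the same ends whose inner centres are not forbidden. Each inner centre is within $c/50$ of a hub or of the centre of a node of the given walk.
\end{lem}

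\begin{proof}
Let the walk have $r$ steps, the $l$-th with displacement $d_l$. For $\rho\in C_m$, let $S_l(\rho)$ be this step rotated by $\rho$. It has displacement $\rho d_l$ and can start at any frame of the appropriate direction. Let $S_l^-(\rho)$ be its reverse. With parameters $\rho_l,\rho_l'\in C_m$, put $O_l=S_l(\rho_l)S_l^-(\rho_l')$ and $O_l'=S_l^-(\rho_l)S_l(\rho_l')$, read from left to right. These preserve directions and have opposite displacements. So
\[
O_1\ S_1(1)\ O_2\ O_1'\ S_2(1)\ O_3\ O_2'\ \cdots\ S_r(1)\ O_r'
\]
is a walk with the same ends.

Every centre in this walk is an affine function of the parameters, and each parameter is used in two steps. Its coefficient is $0$ before the first use and after the second. Between the uses the coefficient is $\pm d_l$, and we call the parameter open. At the $k$ rigid frames of either use, the coefficient takes $k$ further distinct values.

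The parameters are opened and closed in the same order, and at every inner node some parameter is open. Hence the inner centres are non-constant functions. Their coefficients tell them apart, except among the nodes and rigid frames of a single step $S_l(1)$, where the centres differ by non-zero constants.

Choose the parameters independently and uniformly among the elements of $C_m$ within $1/1000$ of $1$. Each of the $O(1)$ unwanted coincidences has probability $O(1/m)$, so some choice avoids them all. At most two of the $O_l$ are open at any time, which gives the distance bound.
\end{proof}

\begin{lem}\label{LoopLem}
There is a wire $\cL$ of length $O(1)$ from $(0,1)$ to $(0,-1)$ with all inner centres in $\Omega$.
\end{lem}

\begin{proof}
Take $a,b\in C_m$ with $-a=e^{i/10}+o(1)$ and $b=e^{-i/10}+o(1)$. We use half turns only. Starting at $(0,1)$, repeat the displacements $-2ca,\,2cb$ five times. Next take eleven steps, alternately $-2c\rho$ and $2c\rho'$, where $\rho$ runs twice through $C_3$ and $\rho'$ once through $C_5$. These have total displacement $0$ and reverse the direction. Finally repeat $2ca,\,-2cb$ five times, arriving at $(0,-1)$.

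The eleven steps stay within $11c$ of a point near $20c\cos(1/10)$. So after the first and last steps are removed, all nodes and hubs are at distance more than $c$ from the complement of $\Omega$. Replace this middle part using Lemma \ref{WireLem}, forbidding the centres in the first and last steps. The inner centres of those two steps are $-2ca$, $2cb$, and points near $-ca$ and $cb$. They are distinct and lie in $\Omega$.
\end{proof}

\subsection{Construction}

Put $N=k_1^2$. The next configuration can do without any set of its terminals, at the cost of using some of a much smaller set of ports.

\begin{proposition}\label{AbsProp}
There is a simple configuration $\cA$ of size $O(1)$, consisting of $N$ terminals, at most $N/96$ ports, and ordinary frames. The ports form three groups $\Pi_0,\Pi_1,\Pi_2$, and the following hold.
\begin{enumerate}
\item The centre $p$ of a terminal satisfies $\alpha(p)=p=o(c)$. An ordinary centre is in $\Omega$ or has modulus less than $c/10$.
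\item The centre $p$ of a port in $\Pi_j$ is in $\Omega$ and satisfies $|\alpha(p)-20c\,\omega^j|<3c$.
\item For any $j$ and any set of terminals, these terminals, all ordinary frames, and a suitable subset of $\Pi_j$ can be partitioned into edges.
\end{enumerate}
\end{proposition}

\begin{proof}
Two half turns lead from $(0,1)$ to $(2c(b-a),1)$, for any $a,b\in C_m$. Take one $a$ and $N$ values of $b$, all in $C_{m/3}$ and equal to $-1+o(1)$. This gives the terminals.

For $j=0,1,2$, take instead $a,b\in\omega^jC_{m/3}$ with $-a,b=1+o(1)$, and repeat the two half turns five times. We reach the \textit{station} $(P_j,1)$, where $P_j=20c+o(c)$, and $\alpha(P_j)=\omega^jP_j$ by \eqref{TwistEq}. Each $\rho\in C_m$ gives a hub $P_j-c\rho$ at the station. Its rigid frames have centres $P_j-\rho(c+p_f)$, and it has three new options with centres $P_j+c(i^l-1)\rho$, $l=1,2,3$. All these centres satisfy the second property. For all but $O(1)$ values of $\rho$ they avoid any $O(1)$ centres chosen before, and we then call the hub \textit{fresh}.

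At each station take $k_1$ fresh hubs. For each, form an \textit{optional edge} from its rigid frames and one new option. Its primary frames and its option are its $k_1$ \textit{slots}. Each station thus has $N$ slots. Take $k_1$ further fresh hubs at each station, and from each keep just one new option, called a \textit{spare}. Let $\Pi_j$ consist of the spares and the secondary frames of the optional edges at station $j$. There are $3k_1(k_2+1)\le N/96$ ports.

Call a frame \textit{linked} if it is joined to $(0,1)$ by a walk of length $O(1)$ whose nodes and hubs are each $o(c)$ or at distance more than $c/2$ from the complement of $\Omega$. Terminals and options at stations are linked. So are primary slots. Indeed, for $t=c(2\rho+2\rho'-3)$, the half turns $-2cu,\,2c\rho u,\,-2cu,\,2c\rho'u$ lead from $(q+cu,u)$ to $(q+tu,u)$. By Lemma \ref{WireLem}, any two linked frames are joined by a wire with new inner centres, all in the region allowed for ordinary frames.

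A \textit{selector} for linked frames $a_1,\dots,a_r$ is a set of frames with new centres which, together with any one $a_l$, can be partitioned into edges. For $r=2$, take the inner frames of a wire. For bounded $r>2$, take the rigid frames and the three new options $b_1,b_2,b_3$ of a fresh hub. Add selectors for $(a_1,b_1)$ and $(a_2,b_2)$, and inductively one for $(b_3,a_3,\dots,a_r)$. To cover $a_l$, let the rigid frames form an edge with $b_{\min(l,3)}$. The selector attached to that option takes $a_l$, and the other two selectors take their own options.

We add $3N$ selectors, each for the list of all terminals, slots and spares. The ordinary frames are the slots and the frames of these selectors. This defines $\cA$.

For the third property, write the number of omitted terminals as $k_1r+s$ with $0\le r\le k_1$ and $0\le s<k_1$. Use $k_1-r$ optional edges at station $j$. There remain $N-k_1r-s$ terminals and $2N+k_1r$ slots. Together with $s$ spares at station $j$, these are $3N$ frames, and we assign one to each selector.
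\end{proof}

In the three configurations
\begin{equation}\label{ListEq}
\cR\cup\{\sigma_0,\sigma_1,\sigma_2,\sigma_3\},\qquad\cL,\qquad\cA,
\end{equation}
every hub and every centre of a node is $c$ times a sum of $O(1)$ roots of unity. So all centres and their $\alpha$-images are $O(c)$. We now fix $c$ so that all centres have modulus less than $1/20$. From here on, constants may depend on $c$.

\section{Vertices}\label{SecVer}

Some vertices need individual treatment: the mirror vertices, the vertices half covered by $A_0$, and the exceptional vertices. Let $\Sigma$ be the set of exceptional vertices of all pairs of frames with distinct centres in one of the configurations \eqref{ListEq}. It has $O(1)$ members, all of radius less than $1/10$.

A set of vertices is \textit{thin} if they lie in $F[\theta,\theta^{-1}]$ and there are $O(1)$ of them for each value of $(\deg,\lfloor\Phi\rfloor)$. It is \textit{sparse} if, apart from a thin set and mirror vertices, all its members meet a union of $O(1)$ lines that miss $0$. The set $\Sigma$ and the vertices met by what $A_0$ covers form a thin set.

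\begin{lem}\label{ClearLem}
Let $\cC$ be a simple subset of a configuration in \eqref{ListEq}, let $f\in\cC$, and let $Z$ be sparse. Suppose $v$ is not exceptional for any $(f,f')$ with $f'\in\cC\setminus\{f\}$. Then for all but $O(1)$ points $y\in f^{-1}(v)$, the $[f'(y)]$ with $f'\ne f$ are free vertices outside $Z$, distinct from each other and from $v$.
\end{lem}

\begin{proof}
Lemma \ref{LineLem} deals with the mirrors and the lines. If two frames give the same vertex, then $y$ is on the perpendicular bisector of their centres, which leaves at most two choices. Every frame has the form $\lambda\theta^jy+p$ with $\lambda,p\in F$ and $|j|\le1$. So if $f'(y)$ is a Laurent polynomial in $\theta$, then so is $f(y)$, and their degrees differ by at most $2$. Their heights differ by $O(1)$. Hence only $O(1)$ members of a thin set can occur, each for at most two $y$ for a given $f'$.
\end{proof}

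\begin{proposition}\label{VerProp}
There is a sparse set $Z$ of vertices in $B$, containing $\Sigma$ and all mirror vertices in $B$, such that $A_0$ and a family of cells cover the origin and the vertices of $Z$ exactly once, and cover nothing else.
\end{proposition}

\begin{proof}
Start with $A_0$, and call a vertex \textit{touched} once part of it is covered. We deal with three cases in turn.

\begin{case*}[Free vertices in $\Sigma$]
Let $v\in\Sigma$ be free and untouched. If $|v|<c/2$, take $f=\sigma_0$. Otherwise take a primary $f$ with $|p_f+c|\ne|v|$. This is possible because $\pm t_1$ are primary centres and $t_1\notin i\R$. In either situation $|v|$ is not the distance from $p_f$ to another centre of $\cR\cup\{\sigma_0\}$. By Lemma \ref{ClearLem}, this edge has a realisation through $v$ by distinct untouched free vertices. They lie in $B$, since their radii are less than $1/5$. After $O(1)$ such edges are added, every free vertex of $\Sigma$ is touched, and the touched vertices still form a thin set.
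\end{case*}

\begin{case*}[Half covered vertices and exceptional mirror vertices]
Let $\Sigma'$ consist of $[\varepsilon]$, the mirror vertices in $\Sigma$, and the negatives of these. The \textit{starts} are the members of $\Sigma'\setminus\{[\varepsilon]\}$ and the vertices $[c+y]$ with $y\in A_0$. Each start has exactly one uncovered $C_m$-orbit.

No start is exceptional for a pair $(\sigma_0,f)$ with $f\in\cR\cup\{\sigma_1\}$. Indeed, for $f(y)=\lambda(y-p_f)$ the exceptional vertex is $[-\lambda^2(c+p_f)]$. If $f$ is primary or $f=\sigma_1$, then $\lambda^2=\pm1$, and $c+p_f$ is some $c+ht_l$ or $(1+i)c$. The vertex is then free and contained in $K$. If $f$ is secondary, the vertex is $[a\theta^2+b\theta]$ with $a,b\in F\setminus\{0\}$, which is free and has no constant term. Neither kind is a start.

From each start we grow an infinite path of cells. Let $v$ be the current end of the path. Consider $z\in v$ with $|\arg z|\le\pi/12$, and put $y=z-c$. The realisation of $\cR\cup\{\sigma_1\}$ at $y$ lies in $B$ by Lemma \ref{ConeLem}, and
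\[
\Phi(\sigma_1(y))=|\alpha(z)-(1+i)c|.
\]
Fix $z_0\in v$ and take $z=\rho z_0$. Then $\rho$ ranges over an arc of length $\pi/6$. By \eqref{TwistEq}, for at least $m/36-O(1)$ of these $\rho$, the point $\alpha(z)$ is $0$ or makes an angle at most $5\pi/12$ with $-(1+i)$. For these we have $\Phi(\sigma_1(y))\ge\Phi(v)+c/3$.

By Lemma \ref{ClearLem}, we can choose such a $z$ for which the new vertices are free, distinct and untouched. One of the cells $(y;0,1)$ and $(y;1,0)$ then completes $v$, covers the rigid vertices, and covers half of $[\sigma_1(y)]$. This last vertex is the new end. It was free and untouched, so it is not in $\Sigma$.

We extend the countably many paths one cell at a time, returning to each infinitely often. Every end is then eventually completed. To justify the use of Lemma \ref{ClearLem}, note that there are $O(1)$ starts of each degree. The successive ends of a path have the same degree, and their heights increase by at least $c/3$. The rigid vertices differ from the current end by at most $1$ in degree and $2c$ in height. So the touched vertices form a thin set throughout, with a constant independent of our choices.
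\end{case*}

\begin{case*}[The other mirror vertices]
These come in pairs $[x],[-x]$ outside $\Sigma$, with $0<x\le1$. Choose a set $M\subset C_m$ of large constant size such that each $\rho\in M$ has $|\arg\rho|\le\pi/12$, and $\rho\R$ contains no inner centre of $\cL$. The \textit{candidates} for $x$ are the realisations of $\cL$ at $\rho x$ with $\rho\in M$. Their ends are $[-x]$ and $[x]$. Their inner vertices are in $B$ by Lemma \ref{ConeLem}, and they meet the lines $f(\rho\R)$, which miss $0$. By Lemma \ref{ClearLem}, the inner vertices are free, distinct and untouched for all but $D_1$ candidates, where the constant $D_1$ is independent of $M$.

Two candidates for different $x$ \textit{conflict} if they share an inner vertex. Fix $x$, an element $\rho'\in M$, and inner frames $f,f'$. By Lemma \ref{LineLem}, $f(\rho x)\in Gf'(\rho'\R)$ for only $O(1)$ values of $\rho$. For each of them, comparing radii leaves at most two $x'$ with $[f(\rho x)]=[f'(\rho'x')]$. So the candidates for $x$ have at most $D_2|M|$ conflicts in total, where the integer $D_2$ is also independent of $M$.

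At least half of the candidates for $x$ therefore have at most $2D_2$ conflicts each. If $|M|/2-D_1\ge12D_2$, then Lemma \ref{TransLem} selects for every $x$ a candidate with free, distinct, untouched inner vertices, so that no two conflict. Follow each selected wire from one end. At each step, use the cell that completes the current node and covers one $C_m$-orbit of the next. Both ends are single $C_m$-orbits, so every vertex of the wire is covered exactly once.
\end{case*}
The set $Z$ of all touched vertices has the required properties.
\end{proof}

\section{Tilings}\label{SecTil}

Let $V$ be the set of vertices in $B$ outside $Z$. They are free and not in $\Sigma$. A realisation is \textit{proper} if it consists of distinct members of $V$. It remains to partition $V$ into proper realisations of edges.

We use the absorber $\cA$ and the edge $\cE=\cR\cup\{\sigma_2\}$, where $\sigma_2(y)=c-y$ has centre $c$. All frames of $\cE$ count as ordinary. By passing to an infinite set of values of $m$, we assume that the numbers of frames of each kind are constant and that all centres converge. The centres of $\cR$ and of the terminals tend to $0$.

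\subsection{Weights}

Put
\[
r_0=1-\frac c4,\qquad\delta=\frac1{2+48|\cA|},\qquad\beta=\frac1{20}\Bigl(\frac\delta2\Bigr)^k,\qquad\kappa=\frac\beta{20k^2}.
\]
Let $\eta<c/10$ be a small positive constant, and let $J$ be the set of numbers within $2\eta$ of $\{0,r_0,1\}$. For $f\in\cR$ and $|v|\ge c/3$, the function $|c-y|^2$ on the circle containing $f^{-1}(v)$ has the form $a+b\cos\vartheta$ with $b\ge c^2/2$. So we can fix $\eta$ such that
\begin{equation}\label{ArcEq}
|c-y|\in J\ \text{ for at most }\kappa m\text{ points }y\in f^{-1}(v).
\end{equation}

Let $\chi\colon[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]\setminus J$, and equal to $0$ within $\eta$ of $\{0,r_0\}$ and on $[1-\eta,\infty)$. Let $\psi(y)\in[0,24]$ be a continuous function of $\arg y$ with mean $1$, supported in $|\arg y|\le\pi/12$. Let $d(r)=\delta$ for $r<r_0$, and $d(r)=0$ otherwise. Write $M_p\varphi(r)$ for the mean of $\varphi$ on the circle with centre $p$ and radius $r$. Define
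\[
\varphi_\cA(y)=\frac{\chi(|y|)\,d(|y|)\,\psi(y)}N,\qquad\nu=\sum_pM_p\varphi_\cA,
\]
where the sum is over the limit centres of the ordinary frames of $\cA$, one for each frame. Then $d+\nu\le1/2$.

We choose $\varphi_\cE(y)=b(|y|)\psi(y)$, where $b$ is continuous, $0\le b\le\chi/k$, and
\[
kb=\chi\cdot(1-d-\nu-M_c\varphi_\cE).
\]
Such a $b$ exists by the contraction principle. Indeed $24/k<1/2$, so the right side divided by $k$ maps this set of functions into itself, with Lipschitz constant at most $24/k$ in the supremum norm.

For $\cC=\cE$ or $\cA$, give the realisation of $\cC$ at $y$ the \textit{mass} $\varphi_\cC(y)/(2m)$. By Lemma \ref{ConeLem} and Proposition \ref{AbsProp}, realisations of positive mass lie in $B$, and their terminals and ports have radius less than $r_0$.

Fix $v\in V$ and $f\in\cC$. By Lemma \ref{ClearLem}, all but $O(1)$ of the realisations of positive mass with $[f(y)]=v$ are proper. Their total mass is a Riemann sum of the uniformly continuous function $\varphi_\cC$, and equals $M_{p_f}\varphi_\cC(|v|)+o(1)$. Hence, up to $o(1)$, the proper realisations through $v$ have the following total masses, evaluated at $|v|$:
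\begin{equation}\label{MassEq}
\begin{array}{ll}
v\text{ ordinary:}&kb+M_c\varphi_\cE+\nu\le1-d,\\
v\text{ a terminal:}&\chi d\le d,\\
v\text{ a port:}&\text{at most }(N/96)(24\delta/N)=\delta/4.
\end{array}
\end{equation}
Equality holds in the first two lines when $|v|\notin J$.

\subsection{Construction}

Colour $V$ red, blue and white. A realisation is \textit{well coloured} if its ordinary vertices are white, its terminals are red or blue, and its ports are blue. The \textit{body} of a realisation consists of all its vertices other than ports.

\begin{proposition}\label{PackProp}
There are a colouring of $V$ and a family of well coloured proper realisations of $\cE$ and $\cA$ with the following properties.
\begin{enumerate}
\item The bodies are pairwise disjoint, and no vertex is a port twice.
\item Let $U$ be the set of vertices of $V$ in no body. Every $x\in U$ is the option vertex of a proper realisation of $\cE$, called its helper, whose rigid vertices are red terminals of members of the family. Different helpers are disjoint.
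\end{enumerate}
\end{proposition}

\begin{proof}
Colour each $v$ independently, red and blue with probability $d(|v|)/2$ each, and white otherwise. Form a hypergraph on $V$ together with a duplicate $v^*$ of each blue vertex $v$. Each well coloured proper realisation of positive mass gives a hyperedge, consisting of its body and the duplicates of its ports. Its weight is its mass divided by its probability of being well coloured. That probability is bounded below by a positive constant, so the weights are $O(1/m)$. Each vertex is in $O(m)$ hyperedges. Since $\cE$ and $\cA$ are simple, any two vertices are together in $O(1)$ hyperedges.

Given the colour of $v$, the expected load of $v$ or $v^*$ is the relevant line of \eqref{MassEq} divided by $1-d$, $\delta$ or $\delta/2$ respectively, up to $o(1)$. So it is at most $1+o(1)$, and for $v\in V$ with $|v|\notin J$ it equals $1+o(1)$.

For $x\in V$, consider the realisations of $\cE$ at $y=c-z$, where $z\in x$ and $\pi/6\le|\arg z|\le\pi/4$. There are $m/6+O(1)$ of them, and they satisfy $c/2\le|y|\le1-c/2$. So their rigid vertices have radii between $c/3$ and $r_0$ and outside $J$. All but $O(1)$ are proper. Call the proper ones whose rigid vertices are all red the \textit{candidates} for $x$. Their expected number is at least $3\beta m$.

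Each load, and each number of candidates divided by $m$, depends on the colours of $O(m)$ other vertices, and each of these colours affects it by $O(1/m)$. Each colour is involved in $O(m)$ such quantities. By bounded differences and the local lemma, some colouring makes all of them lie within $m^{-1/3}$ of the above expectations. Fix this colouring.

For $v\in V$ and distinct $f,f'\in\cE$, take as a test set the vertices $[f'(y)]\in V$ with $y\in f^{-1}(v)$ and radius outside $J$. Lemma \ref{NibLem} gives a matching, that is, a family with the first property, such that $U$ has at most $\kappa m$ members in each test set.

For $x\in U$, at most $2k\kappa m\le\beta m$ candidates have a rigid vertex in $U$. Discard them, leaving at least $\beta m$. A red vertex outside $U$ is a terminal, so any remaining candidate can serve as the helper of $x$.

By \eqref{ArcEq} and the test sets with $f'=\sigma_2$, a given vertex is a rigid vertex of at most $3k\kappa m$ candidates for members of $U$. So each remaining candidate shares a rigid vertex with at most $3k^2\kappa m$ others. As $18k^2\kappa<\beta$, Lemma \ref{TransLem} provides disjoint helpers.
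\end{proof}

\begin{proposition}\label{MatchProp}
The set $V$ can be partitioned into proper realisations of edges.
\end{proposition}

\begin{proof}
Take the family of Proposition \ref{PackProp}, and call its realisations of $\cA$ \textit{absorbers}. The height of the absorber at $y$ is $\Phi(y)$, so its terminals have height $\Phi(y)+o(c)$. Choose $j$ such that $\alpha(y)$ is $0$ or makes an angle at most $\pi/3$ with $-\omega^j$. Call the ports in $\Pi_j$ \textit{upper}. By Proposition \ref{AbsProp}, their heights are at least
\[
|\alpha(y)-20c\,\omega^j|-3c\ge\Phi(y)+7c .
\]
Only upper ports will be used.

Say that one absorber \textit{feeds} another if an upper port of the first is a terminal of the second, or is a member of $U$ whose helper contains a terminal of the second. The rigid vertices of the helper of $x$ have height at least $\Phi(x)-c-o(c)$. So the second absorber is higher than the first by at least $5c$.

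We decide which ports each absorber uses by induction on $\lfloor\Phi(y)/(5c)\rfloor$. When an absorber is reached, the decisions of all absorbers feeding it are known. Declare one of its blue terminals \textit{taken} if another absorber uses it as a port. Declare one of its red terminals taken if it is in the helper of some $x\in U$ that is not used as a port. Both conditions depend only on the feeding absorbers. By Proposition \ref{AbsProp}, the terminals not taken, the ordinary vertices, and some of the upper ports can be partitioned into realisations of edges. Fix such a partition. The ports in it are the ones this absorber uses.

Collect all these realisations, the realisations of $\cE$ in the family, and the helpers of those $x\in U$ that are not used as ports. An ordinary vertex is covered once, within its own body. A terminal is covered by its own absorber if it is not taken, and otherwise by exactly one port or helper. A member of $U$ is covered once, either as a port or by its helper. So we have a partition of $V$.
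\end{proof}

\begin{proof}[Proof of the Theorem]
Each realisation in Proposition \ref{MatchProp} is covered exactly by one cell. These cells, the cells of Proposition \ref{VerProp}, and $A_0$ cover every point of $B$ exactly once and cover nothing else. By Proposition \ref{RedProp}, $B$ is $m(k+1)$-divisible. This holds for infinitely many $m$.
\end{proof}

\end{document}
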